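\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bE}{\mathbf E}
\newcommand{\tb}{\mathtt b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\di}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}

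\title{Relaxation of long-wave packets of the FPUT chain\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the infinite Fermi-Pasta-Ulam-Tsingou (FPUT) chain with symmetric quartic potential, in the Gibbs state at small temperature $\beta^{-1}$. We follow, at the speed of sound, a localized packet of normal modes with wave numbers $k$ of order $\beta^{-\varepsilon}$, where $\varepsilon>0$ is arbitrarily small. We prove that its energy relaxes to equilibrium at the rate $\mathrm{const}\cdot\beta^{-2}|k|^{5/3}$ predicted by the phonon Boltzmann equation, with the predicted constant. The dynamics is purely Hamiltonian, and the result covers arbitrarily many relaxation times. In particular the energy of the packet is an adiabatic invariant for $t\ll\beta^2|k|^{-5/3}$, and no longer.
\end{abstract}

{\bf Keywords:} Fermi-Pasta-Ulam-Tsingou chain, thermalization, adiabatic invariants, phonon Boltzmann equation, Gibbs measure.

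\section{Introduction and Main Results}

The symmetric FPUT chain, often called the $\beta$-model, has the Hamiltonian
\begin{equation}\label{fpu}
H=\sum_j\Big(\frac{p_j^2}{2}+V(q_{j+1}-q_j)\Big),\qquad V(x)=\frac{x^2}{2}+\tb\,\frac{x^4}{24},\qquad \tb>0 .
\end{equation}
In this paper $\tb$ is fixed and $\beta$ denotes the inverse temperature. The purpose of the experiment of Fermi, Pasta, Ulam and Tsingou \cite{FPU} was to measure how fast the energy of a long wave is shared with the other normal modes. We compute this rate for long waves travelling in an infinite chain at low temperature.

The rigorous theory of FPUT chains in the thermodynamic limit has concentrated on showing that such an exchange is slow; see \cite{survey} for a recent account. Building on the averaging theory of Carati \cite{Carati}, Maiocchi, Bambusi and Carati \cite{MBC} proved that energies of packets of normal modes are adiabatic invariants for times of order $\beta$. Grava, Maspero, Mazzuca and Ponno \cite{GMMP}, whose paper is our starting point, obtained this time scale for the Toda integrals and for related packets, for the potential $V(x)-x^3/6$. They also pointed out that thermalization is expected on a longer time scale. Estimates of this kind cannot show that it takes place.

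A prediction for the relaxation comes from kinetic theory. Pereverzev \cite{Per} deduced from the linearized phonon Boltzmann equation that in the chain \eqref{fpu} a mode of small wave number $k$ loses its excess energy at a rate proportional to $|k|^{5/3}$. The collision operator was then analyzed rigorously by Lukkarinen and Spohn \cite{LS08}, who stated its connection with the Hamiltonian dynamics as a conjecture. In our units the predicted rate is
\begin{equation}\label{rate}
\Gamma(k)=\gamma\,\frac{\tb^2}{\beta^2}\,|k|^{5/3},\qquad \gamma:=\frac{\mathrm B(\frac13,\frac13)}{48\cdot 2^{1/3}\,\pi},
\end{equation}
where $\mathrm B$ is Euler's beta function. For nonlinear Schr\"odinger equations, kinetic theory has been justified on the kinetic time scale by Lukkarinen and Spohn \cite{LS11} in dimension $d\ge4$, and by Deng and Hani \cite{DH1,DH2} in dimension $d\geq 3$. For the chain \eqref{fpu}, Vassilev and Wu \cite{VW} reach, for data out of equilibrium, times up to the power $2/3$ of the kinetic time. At such times the spectrum has not yet changed at leading order. We refer to \cite{GLM} for a review.

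Our main result is a derivation of the law \eqref{rate} from Hamilton's equations. We consider the energy carried by the right-moving modes with wave numbers of order $\kappa=\beta^{-\varepsilon}$, inside a window which moves with the speed of sound and is much wider than the dispersive spreading of the packet. We prove that its conditional expectation, given the initial data in the window, is obtained by damping each mode by the factor $e^{-\Gamma(k)t}$. The estimate is uniform on a time interval much longer than
\begin{equation}\label{tk}
t_\kappa:=\Gamma(\kappa)^{-1}=\frac{\beta^2}{\gamma\,\tb^2\kappa^{5/3}} .
\end{equation}
As a consequence $t_\kappa$ is the exact lifetime of the packet energy as an adiabatic invariant, and an excess of energy placed in the packet is lost on this time scale. To our knowledge, this is the first derivation of a kinetic relaxation law for the one-dimensional FPUT chain that reaches the times at which the relaxation occurs.

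The result has three limitations. It concerns deviations from equilibrium of the size of the thermal fluctuations. It concerns localized packets of long waves, so it does not settle the conjecture of \cite{LS08}, which is about the total current. Finally it requires a symmetric potential; see Remark \ref{rem:cubic} for the potential of \cite{GMMP}.

The proof has two ingredients. The first is an expansion of the dynamics, in operator norm, for times slightly shorter than $\beta^2$. We grade the Liouville operator by polynomial degree, as is customary for stochastic lattice gases \cite{LQSY}. The idea of controlling a whole Dyson series by a square root bound on its first term is taken from the work of Black, Drogin and Hern\'andez \cite{BDH} on random Schr\"odinger equations. The invariance of the Gibbs measure controls the remainders, as in \cite{LS11,BGSS}. The second ingredient takes us beyond the range of this expansion. Long waves travel at almost the maximal speed of propagation, so the products of a collision, once left behind, cannot reach the packet again. This is in the spirit of the outgoing subspaces of Lax and Phillips \cite{LP}, and it replaces the assumption of molecular chaos.

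\section{Statement of results}

\subsection{Packets of long waves}

We use the variables $p_j$ and $r_j:=q_{j+1}-q_j$, $j\in\Z$, in which the equations of motion read
\begin{equation}\label{eom}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}).
\end{equation}
The Gibbs measure is the product measure
\[
\di\mu=\prod_{j\in\Z}Z^{-1}e^{-\beta(p_j^2/2+V(r_j))}\,\di p_j\,\di r_j .
\]
We denote by $\la\cdot\ra$ the average and by $\norm{\cdot}$ the norm of $L^2(\mu)$. The flow $\phi^t_H$ of \eqref{eom} is defined $\mu$-almost everywhere, preserves $\mu$ and commutes with translations (see \cite{LLL} and Appendix \ref{app:cone}).

Let $c:=(\beta\la r_0^2\ra)^{-1/2}=1+O(\beta^{-1})$ be the speed of sound. We arrange all the variables in a single sequence,
\begin{equation}\label{u}
u_{2j}:=\sqrt\beta\,p_j,\qquad u_{2j+1}:=-c\sqrt\beta\,r_j .
\end{equation}
The $u_y$, $y\in\Z$, are independent, with mean zero and variance one. For $\alpha\in\T:=\R/2\pi\Z$ we write $\widehat u(\alpha)=\sum_y u_ye^{-i\alpha y}$. Formally
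\[
\widehat u(k/2)=\sqrt\beta\,\big(\widehat p(k)-2ic\sin(k/2)\,\widehat q(k)\big),\qquad |k|<\pi ,
\]
so $|\widehat u(k/2)|^2$ is proportional to the energy of the right-moving normal mode of wave number $|k|$. The left-moving long waves correspond to $\alpha$ near $\pi$.

Fix $0<\varepsilon\le10^{-3}$ and $0<\delta<\frac1{60}$, and put
\begin{equation}\label{scales}
\kappa:=\beta^{-\varepsilon},\qquad \ell:=\beta^2\kappa^{\frac13-\delta}.
\end{equation}
Fix also a function $\chi\in C_c^\infty((-1,1))$ with $\chi\geq0$ and $\int\chi^2=1$.

\begin{definition}[Packet energy]
A \emph{profile} is a real even function $f\in C_c^\infty(\R\setminus\{0\})$. Let $F$ be the convolution operator on $\Z$ with symbol $f(2\alpha/\kappa)$, $|\alpha|\le\pi$. The normalized excess energy of the packet with profile $f$ and center $z\in\R$ is
\begin{equation}\label{packet}
\cE_f^z:=\sqrt{\frac{2\pi}{\kappa\ell}}\ \sum_{y\in\Z}\chi\Big(\frac{y-z}{\ell}\Big)\Big(u_y(Fu)_y-\la u_y(Fu)_y\ra\Big).
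\end{equation}
We write $\cE_f:=\cE^0_f$ and $\cE_f(t):=\cE_f^{2ct}\circ\phi_H^t$.
\end{definition}

Since the index $y$ counts half lattice spacings, the window of $\cE_f(t)$ moves with speed $c$. With the normalization \eqref{packet} one has $\norm{\cE_f}^2\to\int_\R f^2$ as $\beta\to\infty$. Let $\cF$ be the $\sigma$-algebra generated by the initial data $u_y$ with $|y|\le\ell$.

\begin{theorem}\label{thm:main}
Let $f$ be a profile and put $f_\tau(\xi):=e^{-\tau|\xi|^{5/3}}f(\xi)$. There exist $\beta_0,C,\sigma>0$ such that for any $\beta>\beta_0$ one has
\begin{equation}\label{main}
\big\|\,\bE\left[\cE_f(t)\,|\,\cF\right]-\cE_{f_\tau}\big\|\le C\beta^{-\sigma},\qquad \tau:=t/t_\kappa,
\end{equation}
for every time $0\le t\le\beta^{9/4}$. Here $t_\kappa$ is given by \eqref{tk}, and $\sigma$ depends only on $\varepsilon$ and $\delta$.
\end{theorem}

Note that $t_\kappa$ is of order $\beta^{2+5\varepsilon/3}$, so $\tau$ ranges over an interval whose length diverges with $\beta$.

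\begin{remark}
The decay is not an effect of dispersion. In the time $t_\kappa$ the packet spreads over a length $\kappa^2t_\kappa$, which is of order $\kappa^\delta\ell\ll\ell$. For the harmonic chain one has $\norm{\cE_f(t)-\cE_f}\to0$ at every fixed $\tau$, see \eqref{transport}.
\end{remark}

\begin{remark}\label{rem:cubic}
The potential $\frac{x^2}2-\frac{x^3}6+\tb\frac{x^4}{24}$ of \cite{GMMP} is, up to an affine function, symmetric about $x=1/\tb$, where its second derivative is $1-\frac1{2\tb}$. Thus for $\tb>\frac12$ our results apply, after a rescaling, to that chain held at mean stretch $1/\tb$. They do not apply at mean stretch zero, which is the case studied in \cite{GMMP}.
\end{remark}

\subsection{Lifetime of the adiabatic invariants}

Our first consequence of Theorem \ref{thm:main} is the asymptotic form of the time correlations.

\begin{corollary}\label{cor:corr}
Let $f,g$ be profiles. Uniformly for $0\le t\le\beta^{9/4}$ one has
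\begin{align}
\la\cE_f(t)\,\cE_g\ra&=\int_\R e^{-\tau|\xi|^{5/3}}f(\xi)g(\xi)\,\di\xi+O(\beta^{-\sigma}),\label{corr}\\
\norm{\cE_f(t)-\cE_f}^2&=2\int_\R\big(1-e^{-\tau|\xi|^{5/3}}\big)f(\xi)^2\,\di\xi+O(\beta^{-\sigma}).\label{var}
\end{align}
\end{corollary}

By \eqref{var} and Chebyshev's inequality, for $t\ll t_\kappa$ the variation of the packet energy is, with large probability, small compared with its standard deviation. This is the notion of adiabatic invariance used in \cite{MBC,GMMP}. For $t_\kappa\ll t\le\beta^{9/4}$, instead, the energy is asymptotically uncorrelated with its initial value.

The second consequence concerns states which are perturbed inside the window.

\begin{corollary}\label{cor:relax}
Let $f$ be a profile vanishing on $[-\xi_0,\xi_0]$, and let $\varrho\in L^2(\mu)$ be an $\cF$-measurable probability density. For $\beta>\beta_0$ and $0\le t\le\beta^{9/4}$ one has
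\[
\Big|\int\cE_f(t)\,\varrho\,\di\mu\Big|\le C\norm{\varrho}\big(e^{-\Gamma(\xi_0\kappa)t}+\beta^{-\sigma}\big),
\]
with $C$ independent of $\varrho$, $\beta$ and $t$.
\end{corollary}

For example, one may condition the Gibbs measure on any event of $\cF$ whose probability is much larger than $\beta^{-2\sigma}$. Whatever the event, the mean energy of the packet returns to its equilibrium value.

\subsection{Ideas of the proof}

We identify $L^2(\mu)$ with a Fock space, whose quanta we call phonons. The observable $\cE_f$ is a state of two phonons with momenta $\alpha$ of order $\kappa$. In the frame moving with the sound, a phonon has velocity $1-\cos\alpha\ge0$. Hence these two phonons are almost at rest, while a phonon with $|\alpha|$ of order one leaves the window in a time $w$ of order $\ell$. By the finite speed of propagation, a state in which one phonon has left the window stays orthogonal to the functions of the window at later times. This holds however complicated the later evolution is, so such a state can be discarded.

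The argument works because $\frac53<2$, which leaves room for a length $\ell$ with
\[
\kappa^2t_\kappa\ll\ell\ll\beta^2 .
\]
The first inequality keeps the packet inside the window during its lifetime. The second one allows us to use perturbation theory on the time $w$. We show that, after discarding what has escaped, a step of length $w$ turns $\cE_f$ into $\cE_{f_{\tau_0}}$, where $\tau_0$ is of order $w/t_\kappa$, with an error $o(\tau_0)$. Since the evolution is unitary, the errors of successive steps simply add.

The delicate point is the size of the error. The parameter of the expansion is about $\kappa^{1/6}$, whereas $\tau_0$ is about $\kappa^2$, so counting orders is not enough. A collision which damps the packet creates three phonons, typically fast ones. The nearly trivial collisions can only create or destroy pairs with opposite momenta. Therefore, if nothing escapes, each fast momentum has to be cancelled by a further nontrivial collision, and we show that this provides the missing smallness.

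The paper is organized as follows. In Section \ref{sec:L} we describe the Liouville operator and its Dyson series. In Section \ref{sec:cone} we use the finite speed of propagation to discard the fast phonons. In Section \ref{sec:hist} we estimate the terms in which no phonon escapes, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main} and its corollaries. The more technical proofs are collected in the Appendices.

\paragraph{Notation.} We always assume that $\beta$ is large. We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. We write $A\preceq B$ if $A\le C(\log\beta)^CB$. Constants may depend on $\tb,\varepsilon,\delta,\chi$. They depend on $f$ only through a compact subset of $\R\setminus\{0\}$ containing its support and a bound on finitely many derivatives. For $\alpha\in\T$, $|\alpha|$ is the distance from $2\pi\Z$. We fix a smooth even function $0\le\eta\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Finally we put
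\begin{equation}\label{param}
\lambda:=\frac{\tb}{6\beta},\qquad \rho:=\lambda\sqrt\ell\asymp\kappa^{\frac16-\frac\delta2},\qquad \zeta:=\kappa^{60}.
\end{equation}

\section{Structure of the Liouville operator}\label{sec:L}

The density of $u_y$ is proportional to $e^{-W_y}$, where $W_y(u)=\frac{u^2}2$ for even $y$ and $W_y(u)=\frac{u^2}{2c^2}+\frac{\lambda u^4}{4c^4}$ for odd $y$. In the time $s:=2ct$ the equations \eqref{eom} become
\begin{equation}\label{eomu}
\frac{\di u_y}{\di s}=-\frac12\big(W'_{y+1}(u_{y+1})-W'_{y-1}(u_{y-1})\big).
\end{equation}
Let $\partial_y:=\partial/\partial u_y$, so that $\partial_y^*=-\partial_y+W_y'$ in $L^2(\mu)$. Composition with the flow is a unitary group $e^{s\cL}$, whose generator acts on polynomials as
\begin{equation}\label{L}
\cL=\frac12\sum_y\big(\partial_y^*\partial_{y+1}-\partial_{y+1}^*\partial_y\big).
\end{equation}

Let $h_{y,n}$, $n\geq0$, be the orthonormal polynomials of $u_y$. We identify $\prod_yh_{y,n_y}(u_y)$ with the vector of occupation numbers $(n_y)$ in the bosonic Fock space over $\ell^2(\Z)$, and denote by $a_y^*,a_y$ the creation and annihilation operators. Let $\cH_n$ be the subspace with at most $n$ phonons. The conditional expectation with respect to $(u_y)_{y\in I}$ is the orthogonal projection on the states whose phonons all lie in $I$. \emph{Every estimate on an operator refers to its restriction to $\cH_n$, for each fixed $n$, with constants depending on $n$.}

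\begin{lemma}\label{lem:L}
Put $d_y:=\frac12(a_{y+1}-a_{y-1})$. Then $\cL=\cL_0+\cV+\lambda^2\cR$, where
\begin{equation}\label{V}
\cL_0=\sum_ya_y^*d_y,\qquad \cV=\sum_{y\ \rm odd}\big(\lambda\,a_y^{*3}+\lambda'a_y^{*2}a_y\big)d_y-\text{\rm adjoint},\qquad \lambda'=O(\lambda).
\end{equation}
On each $\cH_n$, the operator $\cR$ is a finite combination, with bounded coefficients, of the operators $\sum_{y\ \rm odd}a_y^{*p}a_y^qd_y$ with $p\ge3$, and of their adjoints.
\end{lemma}

\begin{proof}
For even $y$ one has $\partial_y=a_y$, so \eqref{L} reads $\cL=\sum_{y\ \rm odd}(\partial_y^*d_y-d_y^*\partial_y)$. Let $y$ be odd, and drop it from the notation. We have $uh_n=b_{n+1}h_{n+1}+b_nh_{n-1}$, with $b_0=0$, $b_1=1$ and $b_n=\sqrt n+O(\lambda)$. For $m<n$, integration by parts gives $\la h_n'h_m\ra=\la h_nW'h_m\ra$. Hence
\[
h_n'=\frac n{b_n}h_{n-1}+\frac{\lambda}{c^4}b_nb_{n-1}b_{n-2}\,h_{n-3},\qquad
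\frac n{b_n^2}=\frac1{c^2}+\frac\lambda{c^4}\big(b_{n-1}^2+b_n^2+b_{n+1}^2\big),
\]
the second identity being Freud's equation. Subtracting from it the case $n=1$ we get $n/b_n=\sqrt n\,(1+\frac32\lambda(n-1)+O(\lambda^2))$. Define $\lambda'$ by $2/b_2=\sqrt2(1+\lambda')$. The operator $\partial-a-\lambda'a^*a^2-\lambda a^3$ is then $O(\lambda^2)$, lowers the degree by $1$ or $3$, and vanishes on $h_0,h_1,h_2$. Its normally ordered expansion therefore contains only monomials $a^{*q}a^p$ with $p\ge3$ and $p-q\in\{1,3\}$.
\end{proof}

In particular $\cL$ is bounded from $\cH_n$ to $\cH_{n+2}$, so $\cH_n$ lies in the domain of the generator. In Fourier variables $\cL_0$ is the multiplication by $i\sum\sin\alpha$, the sum being over the momenta of the phonons.

\paragraph{The moving frame.} For an even integer $s$ let $(\cS^s\psi)(u):=\psi((u_{y+s})_y)$, and put
\[
\cU^s:=\cS^se^{s\cL},\qquad \cU_0^s:=\cS^se^{s\cL_0}.
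\]
These are unitary groups, $\cU^s\cE_f=\cE_f(s/2c)$, and $\cU_0^s$ is the multiplication by $\prod e^{is(\sin\alpha-\alpha)}$.

The function $\chi_\ell(K):=\ell^{-1/2}\sum_y\chi(y/\ell)e^{-iKy}$ satisfies $|\chi_\ell(K)|\le C_M\ell^{1/2}(1+\ell|K|)^{-M}$ for every $M$. Let $\Psi_f$ be the two-phonon state with wave function
\begin{equation}\label{Psi}
\Psi_f(\alpha,\alpha'):=\sqrt{\frac\pi\kappa}\ \chi_\ell(K)\,\mathbf 1_{\{|K|\le1/(\kappa\ell)\}}\Big(f\big(\tfrac{2\alpha}\kappa\big)+f\big(\tfrac{2\alpha'}\kappa\big)\Big),\qquad K:=\alpha+\alpha' ,
\end{equation}
the measure in each momentum being $\di\alpha/2\pi$. We have $u_yu_{y'}=a_y^*a_{y'}^*1$ for $y\ne y'$, and $u_y^2-1=(1+O(\lambda))a_y^{*2}1$. Therefore
\begin{equation}\label{EPsi}
\norm{\cE_f-\Psi_f}\lesssim\kappa^{10},\qquad \la\cE_f\,\cE_g\ra=\int_\R fg+O(\kappa^{10}).
\end{equation}
On the support of $\Psi_f$ one has $\sin\alpha+\sin\alpha'-K=O(\kappa^2|K|)$, whence
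\begin{equation}\label{transport}
\norm{\cU_0^s\Psi_f-\Psi_f}\lesssim\kappa^2|s|/\ell .
\end{equation}
Moreover the kernel of $F$ decays rapidly on the scale $\kappa^{-1}$. So $\cE_f$ differs by $O(\lambda^M)$ in $L^2(\mu)$, for every $M$, from the quadratic form obtained by keeping only the variables $u_y$ with $|y|\le\ell$.

\paragraph{Vertices.} A \emph{vertex} of type $q\to p$, with $p,q\ge1$, is a normally ordered operator which annihilates $q$ phonons and creates $p$ phonons, changing the total momentum by $0$ (\emph{normal} vertex) or by $\pi$ (\emph{umklapp} vertex). Its \emph{legs} $\alpha_0,\alpha_1,\dots$ are the created momenta and the opposites of the annihilated momenta. It is described by a kernel $\mathsf k$ on the set $\sum\alpha_i=0$, respectively $\sum\alpha_i=\pi$. Its norm on $\cH_n$ is at most a constant times the norm of the corresponding operator $L^2(\T^q)\to L^2(\T^p)$. To \emph{restrict} a vertex means to multiply its kernel by an indicator function. If $A$ is a vertex, then $A(s):=e^{-s\cL_0}Ae^{s\cL_0}$ has kernel $e^{-is\Omega}\,\mathsf k$, where
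\[
\Omega:=\sum_i\sin\alpha_i .
\]

\begin{definition}[Cost]
The \emph{cost} of a vertex is the smallest number $\mathsf c$ such that, for all $1\le T\le\lambda^{-2}$, the operator $L^2(\T^q)\to L^2(\T^p)$ with kernel $|\mathsf k|\min(T,|\Omega|^{-1})$ has norm at most $\mathsf c\,\lambda\sqrt T$.
\end{definition}

The cost does not increase under restriction. A vertex of cost $\mathsf c$ satisfies
\begin{equation}\label{sqrt}
\Big\|\int_IA(s)\,\di s\Big\|\lesssim\mathsf c\,\lambda\min(|I|,|I|^{1/2})
\end{equation}
for every interval $I$ of length at most $\lambda^{-2}$. Time ordering only adds logarithms (compare \cite{BDH}):

\begin{lemma}\label{lem:order}
Let $A_1(s),\dots,A_j(s)$ be continuous operator valued functions on $[0,T]$, $T\ge1$. Assume that $\|\int_IA_i\|\le\mathsf c_i\min(|I|,|I|^{1/2})$ for all intervals $I\subset[0,T]$. Then
\[
\Big\|\int_{0<s_1<\dots<s_j<T}A_j(s_j)\cdots A_1(s_1)\,\di s_1\cdots\di s_j\Big\|\le C_j\,T^{j/2}\log^{j-1}(2T)\prod_i\mathsf c_i .
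\]
\end{lemma}

\begin{proof}
Let $N_j(T)$ be the supremum of the left hand side when all $\mathsf c_i=1$. Then $N_1(T)\le T^{1/2}$. Since $\norm{A_i(s)}\le1$, we have $N_j(T)\le1$ for $T\le1$. Splitting according to the number of times $s_i$ smaller than $T/2$ gives
\[
N_j(T)\le2N_j(T/2)+\sum_{i=1}^{j-1}N_i(T/2)N_{j-i}(T/2).
\]
As $2^{1-j/2}\le1$ for $j\ge2$, the claim follows by induction on $j$.
\end{proof}

\paragraph{The resonant interaction.} Since $\mathbf 1_{\{y\ \rm odd\}}=\frac12(1-(-1)^y)$, the operator $\cV$ is the sum of a normal and an umklapp vertex of each of the types $1\to3$, $2\to2$, $3\to1$. For the types $1\to3$ and $3\to1$ we denote by $\alpha_0$ the \emph{single leg}, namely the one which is alone on its side. The kernel is then a constant times $\lambda\sin\alpha_0$. For the type $2\to2$ we let $\alpha_0,\alpha_1$ be the annihilated legs. The kernel is then a linear combination, with coefficients $O(\lambda)$, of
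\[
E:=\sin\alpha_0+\sin\alpha_1,\qquad E':=\sin\alpha_2+\sin\alpha_3 .
\]
For a vertex with four legs we put $x_1:=\alpha_2+\alpha_3$, $x_2:=\alpha_1+\alpha_3$, $x_3:=\alpha_1+\alpha_2$, so that $x_1+x_2+x_3=-2\alpha_0$, and
\[
P:=\max_l|x_l|,\qquad \Theta:=\prod_{i=0}^3|\pi-\alpha_i| .
\]
Elementary trigonometry gives
\begin{equation}\label{trig}
4\prod_{l=1}^3\Big|\sin\frac{x_l}2\Big|=\begin{cases}|\Omega|&\text{for a normal vertex,}\\ |\Omega-2\sin\alpha_0|&\text{for an umklapp vertex.}\end{cases}
\end{equation}
For an umklapp vertex, choosing real representatives with $\sum\alpha_i=\pi$, one has also
\begin{equation}\label{trig2}
\Omega=4\prod_{i=0}^3\cos\frac{\alpha_i}2-4\prod_{i=0}^3\sin\frac{\alpha_i}2 .
\end{equation}
By \eqref{trig}, resonant normal vertices are nearly trivial:
\begin{equation}\label{pairs}
\text{if $|\Omega|\le\zeta$, the four legs of a normal vertex form two pairs with sums $O(\kappa^{20})$.}
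\end{equation}

Let $\cV^r$ be obtained from $\cV$ by multiplying all kernels by $\eta(\Omega/\zeta)$. Let $\cV^\flat$ be obtained from $\cV^r$ by restricting both $2\to2$ vertices to $|\alpha_0+\alpha_1|\ge\kappa^{22}$, and the umklapp one also to $\min_i|\sin\alpha_i|\ge\frac12$.

\begin{lemma}\label{lem:cost}
Let $A$ be a vertex of $\cV^\flat$ restricted to a measurable set $Z$, and let $\theta\ge\zeta$.
\begin{itemize}
\item[(i)] If on $Z$ all the annihilated legs, or all the created legs, satisfy $|\sin\alpha_i|\le\theta$, then $A$ has cost $\preceq\theta^{1/2}$. In particular the cost is always $\preceq1$.
\item[(ii)] If $A$ is umklapp and $\Theta\le\theta$ on $Z$, the cost is $\preceq\theta^{1/2}$.
\end{itemize}
If $A$ is umklapp of type $1\to3$ or $3\to1$, one has moreover:
\begin{itemize}
\item[(iii)] if $|\sin\alpha_0|\le\theta$ on $Z$, the cost is $\preceq\theta^{5/6}$;
\item[(iv)] if $|\alpha_0|\asymp\kappa$ and $P\ge\theta$ on $Z$, the cost is $\preceq\kappa\,\theta^{-1/2}$;
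\item[(v)] if $|\alpha_0|\asymp\kappa$ and $\min_{i\geq1}|\alpha_i|\le\theta$ on $Z$, where $\kappa^{1/2}\le\theta\le\frac1{32}$, the cost is $\preceq\kappa\,\theta^{1/2}$, and $\Theta\lesssim\kappa\,\theta^2$ wherever the kernel is not zero.
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{app:cost}. The next result, proved in Appendix \ref{app:dyson}, says that the rest of the interaction only produces a frequency shift.

\begin{proposition}\label{prop:dyson}
There exist an integer $J=J(\varepsilon)$ and a normal $1\to1$ vertex, whose kernel $\nu(\alpha)$ is odd and satisfies
\begin{equation}\label{nu}
|\nu(\alpha)|\preceq\lambda^2|\sin\alpha|,\qquad|\nu'(\alpha)|\lesssim\lambda^2\zeta^{-2},
\end{equation}
with the following property. Let $\cW$ be the sum of $\cV^\flat$ and of this vertex, and put
\begin{equation}\label{D}
D_T:=\cU_0^T\sum_{j=1}^J\ \int_{0<s_1<\dots<s_j<T}\cW(s_j)\cdots\cW(s_1)\,\di s_1\cdots\di s_j .
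\end{equation}
Then for all even integers $0\le T\le\lambda^{-2}\kappa^{1/20}$ one has
\begin{equation}\label{dyson}
\cU^T=\cU_0^T+D_T+O(\kappa^{10}),\qquad\norm{D_T}\preceq\lambda\sqrt T .
\end{equation}
\end{proposition}

By \eqref{nu}, item (i) of Lemma \ref{lem:cost} holds also for the $1\to1$ vertex.

\section{Finite Speed of Propagation}\label{sec:cone}

Let $s_*:=3\beta^{9/4}$. Outside the sound cone the influence of the initial data is very small but not zero, so we observe the window with a finite precision. Put $\Delta:=\exp(-\lambda^{-9/5})$, and let $\cF'\subset\cF$ be generated by the integer parts $\lfloor u_y/\Delta\rfloor$, $|y|\le\ell$. We call \emph{test function} a real $\cF'$-measurable function $G$ with $\norm G\lesssim1$ and $\norm G_{L^4(\mu)}\le\beta^2$.

\begin{lemma}\label{lem:cone}
Let $G$ be a test function, $f$ a profile, and $0\le s\le s_*$ an even integer. Then
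\begin{align}
\norm{\cU^{-s}G-\bE\big[\cU^{-s}G\,|\,(u_y)_{y\le2\ell}\big]}&\lesssim\lambda,\label{cone1}\\
\norm{\bE[\cU^s\cE_f\,|\,\cF]-\bE[\cU^s\cE_f\,|\,\cF']}&\lesssim\lambda.\label{cone2}
\end{align}
\end{lemma}

The lemma is proved in Appendix \ref{app:cone}. From now on we fix a test function $G$ and put
\[
\Lambda_s(\psi):=\la G\ \cU^s\psi\ra,\qquad\text{so that}\quad|\Lambda_s(\psi)|\lesssim\norm\psi .
\]

Let $\Pi_m$ be the multiplication by $\prod\eta(\alpha/m)$, the product being over the momenta of the phonons. Let $m_0:=2^{-7}$, and let $m_*$ be a power of $2$ with $m_*\asymp\kappa^{1/8}$. In what follows $m$ is a power of $2$ in $[m_*,2m_0]$. We denote by $T_m$ the smallest even integer larger than $100\,\ell/m^2$. Since $T_m\lesssim\lambda^{-2}\kappa^{1/15}$, Proposition \ref{prop:dyson} applies with $T=T_m$.

We call a vector \emph{admissible} if it is obtained from vectors $\Psi_f$ by a bounded number of applications of the operators $\Pi_m$, $D_{T_m}$, and of linear combinations with bounded coefficients. Admissible vectors have bounded norm and a bounded number of phonons. Let $Q_b$ be the conditional expectation with respect to $(u_y)_{y\ge b}$.

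\begin{lemma}\label{lem:adm}
Every admissible vector satisfies $\norm{\psi-Q_{-2\ell}\psi}\lesssim\kappa^{10}$.
\end{lemma}

The proof is at the end of Appendix \ref{app:dyson}. We can now show that a state containing a fast phonon contributes to $\Lambda_s$ only if it interacts before that phonon has left the window.

\begin{proposition}\label{prop:escape}
Let $\psi$ be admissible and let $s\le s_*$ be an even integer. If $s\ge T_m$, then
\begin{equation}\label{escape}
\Lambda_s\big((1-\Pi_m)\psi\big)=\Lambda_{s-T_m}\big(D_{T_m}(1-\Pi_m)\psi\big)+O(\kappa^{10}).
\end{equation}
If $s\ge2T_{m_*}$, then
\begin{equation}\label{escape2}
\big|\Lambda_s\big((1-\Pi_m)\psi\big)\big|\preceq\frac{\rho^2}{m\,m_*}\norm\psi+\kappa^{10}.
\end{equation}
\end{proposition}

\begin{proof}
Write $T=T_m$. By \eqref{dyson} and \eqref{cone1}, in order to prove \eqref{escape} it is enough to show that
\begin{equation}\label{out}
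\bE\big[\cU_0^T(1-\Pi_m)\psi\,|\,(u_y)_{y\le2\ell}\big]=O(\kappa^{10}).
\end{equation}
By Lemma \ref{lem:adm} we may replace $\psi$ with $Q_{-2\ell}\psi$. We write $1-\prod_i\eta(\alpha_i/m)$ as a telescopic sum. Each term of the resulting operator is a tensor product of contractions with the one-phonon operator whose kernel is
\[
\mathbf 1_{\{y\le2\ell\}}\mathbf 1_{\{y'\ge-2\ell\}}\int_\T e^{i\alpha z+iT(\sin\alpha-\alpha)}\big(1-\eta(\alpha/m)\big)\frac{\di\alpha}{2\pi},\qquad z:=y-y'\le4\ell .
\]
On the support of the integrand $T(1-\cos\alpha)\ge10\ell$. So the derivative of the phase has modulus at least $10\ell-z\ge6\ell$, while its higher derivatives are bounded by $T$. Integrating by parts $M$ times, we bound the kernel by $C_M(m^2(10\ell-z))^{-M}$. The Schur test now gives \eqref{out}.

To prove \eqref{escape2}, put $\psi':=D_T(1-\Pi_m)\psi$. It is admissible and $\norm{\psi'}\preceq(\rho/m)\norm\psi$. In $\Pi_{m_*}\psi'$ the last vertex of each term of \eqref{D} can be restricted to created momenta $|\alpha|\le m_*$. By Lemmas \ref{lem:order} and \ref{lem:cost}(i),
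\[
\norm{\Pi_{m_*}\psi'}\preceq m_*^{1/2}\,\frac\rho m\norm\psi .
\]
On the other hand, \eqref{escape} with $m_*$ in place of $m$ gives $|\Lambda_{s-T}((1-\Pi_{m_*})\psi')|\preceq(\rho/m_*)\norm{\psi'}+\kappa^{10}$. Since $m_*^{3/2}\lesssim\rho$, the claim follows.
\end{proof}

\section{Bounds on the Collision Histories}\label{sec:hist}

We fix the time step and the corresponding kinetic time,
\begin{equation}\label{step}
w:=T_{m_0}\asymp\ell,\qquad\tau_0:=\frac w{2c\,t_\kappa}\asymp\rho^2\kappa^{5/3}\asymp\kappa^{2-\delta},
\end{equation}
and we abbreviate $D:=D_w$, $\Pi:=\Pi_{m_0}$ and $\tilde f(\xi):=|\xi|^{5/3}f(\xi)$. The errors produced by one step are the admissible vectors
\begin{equation}\label{Xi}
\Xi_0:=\Pi D\Psi_f+\tau_0\Psi_{\tilde f},\qquad\Xi_n:=\Pi\big(D(1-\Pi)\big)^nD\Psi_f,\quad1\le n\le70 .
\end{equation}
In this section we prove the following bound.

\begin{proposition}\label{prop:hist}
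For $0\le n\le70$ and $m_*\le m\le2m_0$ one has
\begin{equation}\label{hist}
\norm{\Pi_m\Xi_n}\preceq\tau_0\big(\kappa^{\frac1{60}-\delta}+\kappa^{-\frac16}m^{\frac32}\big).
\end{equation}
\end{proposition}

We need two lemmas, whose proofs we postpone to the end of the section. The first says that normal collisions do not act on the packet.

\begin{lemma}\label{lem:first}
Let $A$ be any vertex of $\cW$ other than the umklapp $1\to3$ vertex. For every interval $I\subset[0,w]$ one has $\|\int_IA(s)\Psi_f\,\di s\|\lesssim\kappa^{10}\lambda\min(|I|,|I|^{1/2})$.
\end{lemma}

The second one identifies the damping. Insert \eqref{D} in $\Pi(D(1-\Pi))^nD\Psi_f$. We call \emph{principal term} the term with exactly two vertices, the first being the umklapp $1\to3$ vertex restricted to $P\le\kappa^{1/4}$, and the second the umklapp $3\to1$ vertex. It is present only for $n=0$ and $n=1$.

\begin{lemma}\label{lem:principal}
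The principal term equals $-\tau_0\Psi_{\tilde f}$ for $n=0$, and $0$ for $n=1$, up to errors of norm $\preceq\tau_0\kappa^{1/12}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:hist}]
We expand $\Pi_m\Pi(D(1-\Pi))^nD\Psi_f$ into terms with a given sequence of $j$ vertices, $1\le j\le71J$. The operators $\cU_0^w$, $\Pi$, $1-\Pi$ and $\Pi_m$ are Fourier multipliers bounded by one. Hence, by \eqref{sqrt} and Lemma \ref{lem:order}, the norm of a term is $\preceq\rho^j$ times the product of the costs of its vertices. By Lemmas \ref{lem:first} and \ref{lem:order} we may assume that the first vertex is umklapp of type $1\to3$. By Lemma \ref{lem:principal} we may remove the principal term, together with the summand $\tau_0\Psi_{\tilde f}$ of $\Xi_0$.

We split each vertex into restrictions on which, for every leg $\alpha$, each of the numbers $\max(|\alpha|,\kappa^5)$ and $\max(|\pi-\alpha|,\kappa^5)$ lies in a fixed interval $(2^{-i-1},2^{-i}]$, $i\in\Z$. The number of resulting terms is $\preceq1$, so it is enough to bound one of them.

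If the term is not zero, it admits a \emph{history}. This is a sequence of $j+1$ configurations of momenta, the first in the support of $\Psi_f$, the last with all momenta in $[-m,m]$, and each obtained from the previous one by an annihilation and creation at which the kernel of the corresponding vertex is not zero. We fix one history. Because of the splitting, the sizes of the legs in this history can be used in Lemma \ref{lem:cost}, up to constants.

Let $\alpha_0,\dots,\alpha_3$, $P$ and $\Theta$ refer to the first vertex. We have $|\alpha_0|\asymp\kappa$ and $|\Omega|\le\zeta$. Since $x_l=\pi-\alpha_0-\alpha_l$, the identities \eqref{trig} and \eqref{trig2} give
\begin{equation}\label{firstv}
\min_l|x_l|\gtrsim\kappa,\qquad\max_{i\geq1}|\pi-\alpha_i|\asymp P\gtrsim\kappa^{1/3},\qquad\Theta\lesssim\kappa .
\end{equation}
If $|\pi-\alpha_i|\le\kappa^5$ for some $i$, the term is $\preceq\kappa^{5/2}\lesssim\tau_0\kappa^{1/2}$ by Lemma \ref{lem:cost}(ii). We therefore assume the contrary.

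\smallskip\noindent
{\sc Cancellation of the fast momenta.} Let $S_0:=\{i\in\{1,2,3\}:|\alpha_i|>2m\}$. We claim that one can choose, for $i\in S_0$, \emph{distinct} legs of the later umklapp vertices which lie within distance $\kappa^6$ of $-\alpha_i$.

For a nonempty $S\subset S_0$ consider the odd function
\[
g(\alpha):=g_+(\alpha)-g_+(-\alpha),\qquad g_+(\alpha):=\max\Big(0,\ 1-\kappa^{-6}\min_{i\in S}|\alpha-\alpha_i|\Big).
\]
It vanishes on $[-m,m]$, so its sum over the phonons is zero in the first and in the last configuration. Since $g$ is odd, a vertex changes this sum by the sum of $g$ over its legs. For a normal vertex the change is $O(\kappa^{14})$, by \eqref{pairs}. For the first vertex it is at least $|S|$: indeed $|\alpha_i+\alpha_{i'}|>\kappa^6$ for all $i\in S$ and $i'\in\{1,2,3\}$, so that $g_+(-\alpha_{i'})=0$. Hence the later umklapp vertices have at least $|S|$ legs on which $g$ is negative. Each of these legs is within $\kappa^6$ of some $-\alpha_i$, $i\in S$. The claim follows from Hall's marriage theorem.

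The leg chosen for $i\in S_0$ is at distance at most $2|\pi-\alpha_i|$ from $\pi$, while $|\pi-\alpha_i|\asymp1$ for $i\notin S_0$. By Lemma \ref{lem:cost}(ii), the product of the costs of the later umklapp vertices is thus $\preceq\Theta^{1/2}$. The first vertex has cost $\preceq\kappa P^{-1/2}$ by Lemma \ref{lem:cost}(iv). Using \eqref{firstv}, we find that the term is
\begin{equation}\label{general}
\preceq\rho^j\kappa^{3/2}P^{-1/2}\lesssim\rho^j\kappa^{4/3},
\end{equation}
and this bound can still be multiplied by the costs of the normal vertices.

\smallskip\noindent
{\sc Case $j\ge5$.} By \eqref{general} the term is $\preceq\rho^5\kappa^{4/3}\asymp\tau_0\kappa^{\frac16-\frac{3\delta}2}$, which is enough.

\smallskip
If $j\le4$, the last configuration has at most ten phonons, so its total momentum is far from $\pi$. Hence in the remaining cases the number of umklapp vertices is even.

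\smallskip\noindent
{\sc Case $j=4$.} If the last vertex is normal, its cost is $\preceq m^{1/2}$ by Lemma \ref{lem:cost}(i). The term is then $\preceq\tau_0\kappa^{-\delta}m^{1/2}\lesssim\tau_0\kappa^{-1/6}m^{3/2}$, because $m\gtrsim\kappa^{1/8}$.

After the first vertex all four phonons satisfy $|\sin\alpha|\lesssim P$. So if the second vertex is normal its cost is $\preceq P^{1/2}$, and the term is $\preceq\rho^4\kappa^{3/2}\asymp\tau_0\kappa^{\frac16-\delta}$.

Otherwise all four vertices are umklapp. If $P\ge\kappa^{3/10}$, then \eqref{general} gives the bound $\rho^4\kappa^{27/20}\asymp\tau_0\kappa^{\frac1{60}-\delta}$. Let $P<\kappa^{3/10}$. By the definition of $\cV^\flat$ the second vertex is not of type $2\to2$, and by Lemma \ref{lem:cost}(iii) its cost is $\preceq P^{5/6}$. If it is of type $3\to1$, it leaves two phonons with $|\sin\alpha|\lesssim P$, and the third vertex has cost $\preceq P^{5/6}$ for the same reason. If it is of type $1\to3$, it leaves at least two of the phonons $\alpha_1,\alpha_2,\alpha_3$. These lie within $O(P)$ of $\pi$ and must be annihilated by the last two vertices. The product of the costs of these two vertices is then $\preceq P$, by Lemma \ref{lem:cost}(ii). In both cases the term is
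\[
\preceq\rho^4\,\kappa P^{-1/2}\,P^{5/3}\le\rho^4\kappa^{27/20}.
\]

\noindent
{\sc Case $j\le3$.} There are exactly two umklapp vertices. Suppose first that $|\alpha_i|\le2m$ for some $i\ge1$. By Lemma \ref{lem:cost}(v) the first vertex has cost $\preceq\kappa m^{1/2}$, and $\Theta\lesssim\kappa m^2$. The term is thus $\preceq\rho^2\kappa^{3/2}m^{3/2}\asymp\tau_0\kappa^{-1/6}m^{3/2}$.

Suppose now that $S_0=\{1,2,3\}$. Three legs of the second umklapp vertex are within $\kappa^6$ of $-\alpha_1,-\alpha_2,-\alpha_3$; we call them fast. The fourth leg is then within $3\kappa^6$ of $-\alpha_0$. In particular this vertex is not of type $2\to2$.

Its single leg cannot be fast. Indeed, in that case it would create a phonon with $|\alpha|>m$, so it would be the second of three vertices. If it were of type $1\to3$, it would leave at least four phonons with $|\alpha|>m$, and the last vertex cannot annihilate all of them. If it were of type $3\to1$, it would leave exactly two phonons, with the same total momentum $K$ as in the first configuration, and both with $|\alpha|>m$. Only a $2\to2$ vertex can annihilate both. This is excluded by the definition of $\cV^\flat$, since $|K|\le1/(\kappa\ell)<\kappa^{22}$.

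Therefore the single leg is $O(\kappa)$, the cost of the vertex is $\preceq\kappa^{5/6}$, and the term is
\[
\preceq\rho^j\kappa^{11/6}P^{-1/2}\asymp\tau_0\,\rho^{j-2}\big(\kappa^{1/3}/P\big)^{1/2}.
\]
For $j=3$ this is $\lesssim\tau_0\rho$. For $j=2$ the second vertex creates no fast phonon, so it is of type $3\to1$. Since the principal term has been removed, $P>\kappa^{1/4}$, and we obtain $\tau_0\kappa^{1/24}$. All the bounds we have found are dominated by the right hand side of \eqref{hist}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:first}}

The vertices of $\cW$ of types $3\to1$ and $2\to2$ vanish on $\Psi_f$. The $1\to1$ vertex multiplies $\Psi_f$ by $\nu(\alpha)+\nu(\alpha')=O(\lambda^2\zeta^{-2}|K|)$, which is more than enough.

Let $A$ be the normal $1\to3$ vertex. We evaluate $\int_IA(s)\Psi_f\,\di s$ at four momenta $\alpha_1,\dots,\alpha_4$ with sum $K$, where $|K|\le1/(\kappa\ell)$. Summing over the choice of the phonon which is not involved in the collision, we get a constant times $\lambda\sum_{i=1}^4\Phi(\alpha_i)$, where
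\begin{gather*}
\Phi(\alpha):=\sin(K-\alpha)\,\Psi_f(\alpha,K-\alpha)\,\eta\Big(\frac{\Omega(\alpha)}\zeta\Big)\int_Ie^{-is\Omega(\alpha)}\di s,\\
\Omega(\alpha):=\sum_{i=1}^4\sin\alpha_i-\sin\alpha-\sin(K-\alpha).
\end{gather*}
Put $\mathsf m(\alpha):=\min(|I|,|\Omega(\alpha)|^{-1})$. Since $|\Omega'(\alpha)|\le|K|\lesssim1/(\kappa w)$, two values of $\mathsf m$ differ at most by a factor $C/\kappa$. The product of the last two factors of $\Phi$ is $O(\mathsf m)$, and its derivative with respect to $\Omega$ is $O(w\,\mathsf m)$. Moreover all the factors of $\Phi$ except the first are invariant under $\alpha\mapsto K-\alpha$. Hence, for every $\alpha$ and every $i$,
\[
|\Phi'(\alpha)|\lesssim\kappa^{-3/2}|\chi_\ell(K)|\,\mathsf m(\alpha_i),\qquad
|\Phi(\alpha)+\Phi(K-\alpha)|\lesssim|K|\,\kappa^{-3/2}|\chi_\ell(K)|\,\mathsf m(\alpha_i).
\]
If some $\Phi(\alpha_i)$ is not zero, then by \eqref{pairs} the four momenta form two pairs with sums $K+O(\kappa^{20})$. Therefore
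\[
\Big|\sum_i\Phi(\alpha_i)\Big|\lesssim\kappa^{18}\,|\chi_\ell(K)|\sum_i\mathbf 1_{\{|\alpha_i|\asymp\kappa\}}\,\mathsf m(\alpha_i).
\]
For fixed $K$ and $\alpha_i$, the integral of $\mathsf m(\alpha_i)^2$ over the two remaining variables is $\preceq\kappa^{-1}\min(|I|^2,|I|)$, by \eqref{layer} and \eqref{subN}. Integrating over $\alpha_i$ and $K$ we obtain the claim. \qed

\subsection{Proof of Lemma \ref{lem:principal}}

The first vertex creates three phonons with momenta close to $\pi$. Because of the factor $\Pi$, the second vertex must annihilate exactly these three. By \eqref{V} the umklapp $1\to3$ vertex of $\cV$ is $A=-\frac\lambda2\sum_y(-1)^ya_y^{*3}d_y$, and the $3\to1$ vertex is $-A^*$. There are $3!$ complete contractions. Hence the principal term is $\cU_0^{(n+1)w}$ applied to $-(\Sigma_n(\alpha)+\Sigma_n(\alpha'))\Psi_f(\alpha,\alpha')$, where
\begin{gather*}
\Sigma_n(\alpha):=\frac{3\lambda^2\sin^2\alpha}{8\pi^2}\int_\R\mathsf p_\alpha(\Omega)\,\eta(\Omega/\zeta)^2\,\mathsf K_n(\Omega)\,\di\Omega,\\
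\mathsf K_0(\Omega):=\int_0^w(w-s)e^{is\Omega}\di s,\qquad\mathsf K_1(\Omega):=\Big(\int_0^we^{is\Omega}\di s\Big)^2 .
\end{gather*}
Here $\mathsf p_\alpha$ is the density of the image under $\Omega$ of the measure $\di x_1\di x_2$ on $\{P\le\kappa^{1/4}\}$, at fixed $\alpha_0=-\alpha$. We claim that, for $|\alpha|\asymp\kappa$ and $|\Omega|\le\zeta$,
\begin{equation}\label{density}
\mathsf p_\alpha(\Omega)=2^{1/3}\,\mathrm B(\tfrac13,\tfrac13)\,|\alpha|^{-1/3}\big(1+O(\kappa^{1/12})\big).
\end{equation}

Let $(r,\varphi)$ be polar coordinates for $(x_1,x_2)$, and write $\frac12x_1x_2(x_1+x_2)=r^3\mathsf q(\varphi)$. The set $\{P\le\kappa^{1/4}\}$ is convex and lies between two discs centered at the origin with radii $\asymp\kappa^{1/4}$. On it the function $\mathsf g:=\Omega-2\sin\alpha_0=-4\prod_l\sin(x_l/2)$ satisfies
\[
\mathsf g=r^3\mathsf q+O(\kappa^{5/4}),\qquad r\partial_r\mathsf g=3\mathsf g+O(\kappa^{5/4}).
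\]
We are interested in levels with $|\mathsf g|=2|\alpha|(1+O(\kappa^2))$. We take $\mathsf g>0$, the other case being symmetric. On such a level $\partial_r\mathsf g>0$, so each ray meets it at most once, at $r=(\mathsf g/\mathsf q)^{1/3}(1+O(\kappa^{1/4}))$. A ray does meet it if $\mathsf q\ge C\kappa^{1/4}$, and does not if $\mathsf q\le0$. The zeros of $\mathsf q$ are simple, so the angles with $0<\mathsf q<C\kappa^{1/4}$ contribute $O(\kappa^{1/12})$ to the integral of $\mathsf q^{-2/3}$. Thus
\[
\mathsf p_\alpha=\int\frac{r\,\di\varphi}{\partial_r\mathsf g}=\frac{1+O(\kappa^{1/12})}{3\,\mathsf g^{1/3}}\int_{\mathsf q>0}\mathsf q^{-2/3}\di\varphi .
\]
The last integral is twice the area of $\{0<x_1x_2(x_1+x_2)<2\}$. This set has three components of equal area, exchanged by the permutations of $x_1,x_2,-x_1-x_2$. In the first quadrant, the substitution $(x_1,x_2)=(vz,v(1-z))$ gives the area $2^{-1/3}\mathrm B(\frac13,\frac13)$. This proves \eqref{density}.

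Now $\operatorname{Re}\mathsf K_0=(1-\cos w\Omega)/\Omega^2$ has integral $\pi w$, and $\operatorname{Im}\mathsf K_0$ is odd. The function $\mathsf K_1$ is bounded by $4/\Omega^2$ and has integral zero, being the Fourier transform of a continuous function vanishing at the origin. Hence
\[
\int\eta(\Omega/\zeta)^2\,\mathsf K_n\,\di\Omega=\pi w\,\mathbf 1_{\{n=0\}}+O(\zeta^{-1}).
\]
Moreover $|\mathsf K_n|\lesssim w\min(w,|\Omega|^{-1})$, so $\int_{|\Omega|\le\zeta}|\mathsf K_n|\preceq w$. Together with \eqref{density} this gives, up to errors $\preceq\tau_0\kappa^{1/12}$, that $\Sigma_1$ vanishes and that $2\Sigma_0(\alpha)$ equals
\[
\frac{3\,\mathrm B(\frac13,\frac13)}{8\cdot2^{1/3}\pi}\,\lambda^2w\,|2\alpha|^{5/3}=\frac w2\,\Gamma(2\alpha)=c\,\tau_0\Big|\frac{2\alpha}\kappa\Big|^{5/3}.
\]
The lemma follows from $c=1+O(\lambda)$, $|\alpha+\alpha'|\le1/(\kappa\ell)$ and \eqref{transport}. \qed

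\section{Proof of the Main Results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $\sigma_0:=\min(\delta,\frac1{60}-\delta)$ and $s_0:=71w+2T_{m_*}$. We first show that, for every test function and every even $s\in[s_0,s_*]$,
\begin{equation}\label{onestep}
\big|\Lambda_{s+w}(\Psi_f)-\Lambda_s(\Psi_{f_{\tau_0}})\big|\preceq\tau_0\,\kappa^{\sigma_0}.
\end{equation}
By \eqref{dyson} and \eqref{transport},
\[
\Lambda_{s+w}(\Psi_f)=\Lambda_s(\Psi_f)+\Lambda_s(D\Psi_f)+O(\kappa^2),\qquad\kappa^2\asymp\tau_0\kappa^\delta .
\]
For an admissible $\psi$, \eqref{escape} reads $\Lambda_s(\psi)=\Lambda_s(\Pi\psi)+\Lambda_{s-w}(D(1-\Pi)\psi)+O(\kappa^{10})$. We iterate this identity $71$ times, starting from $\psi=D\Psi_f$. The remainder is $\preceq\rho^{72}\lesssim\kappa^{11}$, so with the notation \eqref{Xi} we get
\[
\Lambda_s(D\Psi_f)=-\tau_0\Lambda_s(\Psi_{\tilde f})+\sum_{n=0}^{70}\Lambda_{s-nw}(\Xi_n)+O(\kappa^{10}).
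\]
Since $\Pi_m\Pi_{2m}=\Pi_m$ and $\Pi_{2m_0}\Xi_n=\Xi_n$, we can write
\[
\Xi_n=\Pi_{m_*}\Xi_n+\sum_{m_*\le m\le m_0}(1-\Pi_m)\Pi_{2m}\Xi_n .
\]
We bound the first term by its norm and the others by \eqref{escape2}. Using Proposition \ref{prop:hist} and $\rho\le m_*$ we find
\[
|\Lambda_{s-nw}(\Xi_n)|\preceq\tau_0\Big(\kappa^{\frac1{60}-\delta}+\kappa^{-\frac16}m_*^{\frac32}+\kappa^{-\frac16}\frac{\rho^2}{m_*}\Big)\lesssim\tau_0\big(\kappa^{\frac1{60}-\delta}+\kappa^{\frac1{48}}+\kappa^{\frac1{24}-\delta}\big).
\]
As $\Psi_f-\tau_0\Psi_{\tilde f}=\Psi_{f_{\tau_0}}+O(\tau_0^2)$, this proves \eqref{onestep}.

The difference in \eqref{onestep} is linear in $f$, so the bound can be taken proportional to a fixed $C^M$ norm of $f$. The $C^M$ norm of $f_\tau$ decays exponentially in $\tau$, because $f$ vanishes near the origin. Let $s\le s_*$ be even, and write $s=s'+nw$ with $n\geq0$ minimal such that $s'<s_0+w$. Applying \eqref{onestep} successively to $f,f_{\tau_0},f_{2\tau_0},\dots$ and summing a geometric series, we obtain
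\[
\big|\Lambda_s(\Psi_f)-\Lambda_{s'}(\Psi_{f_{n\tau_0}})\big|\preceq\kappa^{\sigma_0}.
\]
Now $s'\lesssim\ell/m_*^2$. By \eqref{dyson} and \eqref{transport}, replacing $\Lambda_{s'}$ with $\Lambda_0$ produces an error $\preceq\rho/m_*\lesssim\kappa^{1/30}$. Replacing $n\tau_0$ with $\tau=s/(2c\,t_\kappa)$ produces an error $\lesssim\tau_0/m_*^2$. In view of \eqref{EPsi}, we have proved that
\begin{equation}\label{weak}
|\la GX\ra|\preceq\kappa^{\sigma_0},\qquad X:=\cU^s\cE_f-\cE_{f_\tau},
\end{equation}
for every test function $G$.

We have $\norm X\lesssim1$, and the triangle inequality in \eqref{packet} gives $\norm X_{L^4(\mu)}\lesssim\sqrt{\ell/\kappa}$. So $G:=\bE[X\,|\,\cF']$ is a test function, and \eqref{weak} yields $\norm G^2=\la GX\ra\preceq\kappa^{\sigma_0}$. By \eqref{cone2}, applied to both terms of $X$, the same bound holds for $\norm{\bE[X\,|\,\cF]}^2$. This is \eqref{main}, with $\sigma=\varepsilon\sigma_0/3$, when $2ct$ is an even integer.

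Finally, $\|\cE_f^z-\cE_f^{z'}\|\lesssim|z-z'|/\ell$, and $\norm{\cL\cE_f}\lesssim\kappa^{10}$ by \eqref{EPsi} and Lemma \ref{lem:L}. Hence a bounded change of $t$ modifies the left hand side of \eqref{main} by $O(\kappa^{10})$, and the theorem holds for all $0\le t\le\beta^{9/4}$. \qed

\subsection{Proof of Corollary \ref{cor:corr} and Corollary \ref{cor:relax}}

Up to an error $O(\lambda)$ in $L^2(\mu)$, the function $\cE_g$ is $\cF$-measurable. Theorem \ref{thm:main} thus gives $\la\cE_f(t)\cE_g\ra=\la\cE_{f_\tau}\cE_g\ra+O(\beta^{-\sigma})$, and \eqref{corr} follows from \eqref{EPsi}. By the invariance of $\mu$, $\norm{\cE_f(t)}^2=\int f^2+O(\kappa^{10})$, which together with \eqref{corr} gives \eqref{var}.

For Corollary \ref{cor:relax}, we write $\la\varrho\,\cE_f(t)\ra=\la\varrho\,\bE[\cE_f(t)|\cF]\ra$. We then use the Cauchy-Schwarz inequality, \eqref{main}, and $\norm{\cE_{f_\tau}}\lesssim\norm{f_\tau}_{L^2(\R)}\lesssim e^{-\Gamma(\xi_0\kappa)t}$. \qed

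\appendix

\section{Proof of Lemma \ref{lem:cost}}\label{app:cost}

\paragraph{Types $1\to3$ and $3\to1$.} Fix $\alpha_0$ and put $\omega:=|\sin\alpha_0|$. Let $\mathsf A(x)$ be the area of the set of the $(\alpha_1,\alpha_2)$ in $Z$ with $|\Omega|\le x$. One has
\begin{equation}\label{layer}
\int_Z\min(T,|\Omega|^{-1})^2\,\di\alpha_1\di\alpha_2=2\int_{1/T}^\infty\mathsf A(x)\,\frac{\di x}{x^3}.
\end{equation}
The kernel is $O(\lambda\omega)$ and vanishes for $|\Omega|>\zeta$. So the square of the cost is at most a constant times the supremum of $\omega^2\mathsf A(x)/x$ over $\alpha_0$ and $\lambda^2\le x\le\zeta$. We shall use that the set $\{|x_1||x_2|\le v\}\subset\T^2$ has area $\preceq v$ for $v\ge\lambda^2$.

Consider a normal vertex. We have $P\gtrsim|2\alpha_0|\asymp\omega$. By \eqref{trig}, if $|\Omega|\le x$ then the product of the two smallest $|x_l|$ is $\lesssim x/\omega$. Hence
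\begin{equation}\label{subN}
\mathsf A(x)\preceq x/\omega,\qquad x\ge\lambda^2 .
\end{equation}

For an umklapp vertex we claim that
\begin{equation}\label{subU}
\mathsf A(x)\preceq x/\omega^{1/3},\qquad x\ge\lambda^2 .
\end{equation}
If $x\ge\omega$, then $|\Omega|\le x$ implies $|x_1||x_2||x_3|\lesssim x$. The product of the two smallest factors is $\lesssim x^{2/3}$, so $\mathsf A(x)\preceq x^{2/3}\le x/\omega^{1/3}$.

Let $x\le\omega$. By \eqref{trig}, on the set $|\Omega|\le\omega$ we have $|x_1||x_2||x_3|\asymp\omega$, and in particular $P\gtrsim\omega^{1/3}$. We show that on this set
\begin{equation}\label{grad}
\max_{1\le i<j\le3}|\cos\alpha_i-\cos\alpha_j|\gtrsim P^2 .
\end{equation}
For $\{i,j,l\}=\{1,2,3\}$ one has $|\cos\alpha_i-\cos\alpha_j|\asymp|x_l||x_i-x_j|$. Suppose that these three products are at most $c_1^2P^2$, with $c_1$ a small constant, and let $|x_3|=P$. Then $|x_1-x_2|\le c_1^2P$, and either $|x_1|\le c_1P$ or $|x_2-x_3|\le c_1P$. In the first case $\omega\asymp|x_1+x_2+x_3|\asymp P$, while $|x_1||x_2||x_3|\lesssim c_1^2P^3$, a contradiction. In the second case $\alpha_2$ and $\alpha_3$ are within $O(c_1P)$ of $\alpha_1$. With $v:=|\sin\alpha_1|\asymp P$ we then get
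\[
|\Omega|=v(6-4v^2)+O(c_1P),\qquad\omega=v\,|3-4v^2|+O(c_1P).
\]
Thus $|\Omega|\ge\omega+v-O(c_1P)>\omega$, again a contradiction. This proves \eqref{grad}.

Consider the region where $P_0\le P\le2P_0$ and, say, $|\cos\alpha_1-\cos\alpha_2|\gtrsim P_0^2$. There $\alpha_3$ varies in an interval of length $O(P_0)$. For fixed $\alpha_3$, the function $\Omega$ is a trigonometric polynomial of degree one in $\alpha_1$, with derivative $\cos\alpha_1-\cos\alpha_2$. So the region contributes $O(P_0\cdot x/P_0^2)$ to $\mathsf A(x)$. Summing over dyadic $P_0\gtrsim\omega^{1/3}$ we get \eqref{subU}, hence (iii). Summing over dyadic $P_0\gtrsim\theta$ we get (iv), because in that case $x\le\zeta\le\omega$. Under the assumption of (i) one has $\omega\le3\theta$, so (i) follows from \eqref{subN} and \eqref{subU}.

We turn to (ii). By \eqref{trig2}, both $\prod_i|\alpha_i|$ and $\prod_i|\pi-\alpha_i|$ are $O(\theta)$. These conditions and $\Omega$ are invariant under $\alpha_i\mapsto\pi-\alpha_i$, so we may assume $|\alpha_0|\le\pi/2$. Let $C_1$ be a large constant. If $\omega\le C_1\theta$ we use \eqref{subU}. Otherwise we order the legs so that $|\alpha_1|\le|\alpha_2|\le|\alpha_3|$. The products $|\alpha_1||\alpha_2||\alpha_3|\lesssim\theta/\omega$ and $\prod_{i\ge1}|\pi-\alpha_i|\lesssim\theta$ are both small. Hence $\alpha_1$ is close to $0$, $\alpha_3$ is close to $\pi$, and so $\alpha_2$ is close to $-\alpha_0$. It follows that $|\pi-\alpha_3|\lesssim\theta$. Then $\alpha_1+\alpha_2=-\alpha_0+O(\theta)$ gives $|\alpha_2|\gtrsim\omega$, and therefore $|\alpha_1|\lesssim\theta/\omega^2$. For fixed $\alpha_1$ we have $|\partial_{\alpha_2}\Omega|=|\cos\alpha_2-\cos\alpha_3|\ge\frac12$. We conclude that $\mathsf A(x)\lesssim x\,\theta/\omega^2$, which is (ii).

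For (v), say $|\alpha_1|\le\theta$. Then $|\alpha_2+\alpha_3-\pi|\le2\theta$, and $|\Omega|\le\zeta$ gives $2|\sin\alpha_2|\le5\theta$. So one of $\alpha_2,\alpha_3$ is $O(\theta)$, and $\Theta\lesssim\kappa\theta^2$ by \eqref{trig2}. Moreover $|\cos\alpha_2-\cos\alpha_3|\ge1$, whence $\mathsf A(x)\lesssim x\,\theta$.

\paragraph{Type $2\to2$.} We have $\sin\alpha+\sin(K-\alpha)=2\sin(K/2)\cos(\alpha-K/2)$. The set where this function is within $x$ of a given number $e$ has measure $\lesssim\sqrt{x/|K|}$, so
\begin{equation}\label{two}
\sup_{e\in\R}\int_\T\min\big(T,|\sin\alpha+\sin(K-\alpha)-e|^{-1}\big)\,\di\alpha\lesssim\sqrt{T/|K|}.
\end{equation}
Fix $K=\alpha_0+\alpha_1$ and $K'=\alpha_2+\alpha_3$. Then $|E|\le|K|$, $|E'|\le|K'|$ and $\Omega=E+E'$, and the kernel is $\lesssim\lambda(\min(|E|,|E'|)+|\Omega|)$. Restrict a $2\to2$ vertex of $\cV^r$ to $\min(|E|,|E'|)\le2\theta$. By the Schur test and \eqref{two}, the norm in the definition of the cost is
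\begin{equation}\label{22}
\lesssim\lambda\min(\theta,|K|,|K'|)\frac{\sqrt T}{|K|^{1/4}|K'|^{1/4}}+\lambda\min(\zeta T,1)\lesssim\lambda\sqrt{\theta T}.
\end{equation}
This proves (i). Item (ii) follows from (i), since $\Theta\gtrsim1$ for the umklapp $2\to2$ vertex of $\cV^\flat$. \qed

\section{Proof of Proposition \ref{prop:dyson} and Lemma \ref{lem:adm}}\label{app:dyson}

We call a finite sum of vertices \emph{negligible} if each of them has cost $\preceq\kappa^{11}$.

\paragraph{The difference $\cV^r-\cV^\flat$ is negligible.} The part with $|\alpha_0+\alpha_1|<\kappa^{22}$ is negligible by \eqref{22}. For the umklapp vertex we have
\[
E^2+(\cos\alpha_0-\cos\alpha_1)^2=2-2\cos K,\qquad E'^2+(\cos\alpha_2-\cos\alpha_3)^2=2+2\cos K .
\]
Suppose that $|\Omega|\le\zeta$ and that both differences of cosines are at most a small constant $c_1$ in modulus. Then $\cos K=O(c_1^2)$ and $|E|,|E'|=\sqrt2+O(c_1^2)$. Hence $|\sin\alpha_i|=2^{-1/2}+O(c_1)\ge\frac12$ for all $i$. So on the discarded set we may assume, say, $|\cos\alpha_0-\cos\alpha_1|\ge c_1$. There the integral of $\min(T,|\Omega|^{-1})$ over $\alpha_0$ is $\preceq\min(\zeta T,1)\le\sqrt{\zeta T}$. The integral of $(|E'|+|\Omega|)\min(T,|\Omega|^{-1})$ over $\alpha_2$ is $\lesssim\sqrt T$, by \eqref{two}. The Schur test gives the cost $\preceq\zeta^{1/4}=\kappa^{15}$.

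\paragraph{Normal form.} Let $\cB$ be obtained from $\cV-\cV^r$ by multiplying the kernels by $i/\Omega$. Then $[\cL_0,\cB]=\cV^r-\cV$ and $\cB=O(\lambda/\zeta)$. With $Y:=1+\cB+\frac12\cB^2$, a direct computation gives
\begin{equation}\label{nf}
\cL Y=Y(\cL_0+\cW')+O(\lambda^3\zeta^{-2}),\qquad\cW':=\cV^r+\tfrac12[\cV+\cV^r,\cB]+\lambda^2\cR .
\end{equation}
After normal ordering, the commutator is a sum of vertices with $6$, $4$ or $2$ legs, which come from $1$, $2$ or $3$ contractions. Their kernels are smooth, with derivatives of order $M\geq0$ bounded by $C_M\lambda^2\zeta^{-1-M}$. They are odd under the simultaneous change of sign of all the legs, because the kernels of $\cV+\cV^r$ are odd and those of $\cB$ are even. We take them symmetric in the created legs and in the annihilated legs, and examine each type.

Consider a vertex of the commutator, or of $\lambda^2\cR$, with at least three legs on one side. By \eqref{two} and the integrability of $|K|^{-1/2}$, the integral of $\min(T,|\Omega|^{-1})$ over that side, at fixed total momentum, is $O(T^{1/2})$. Over the other side it is $O(T)$. By the Schur test the cost is $\lesssim\sup_T\lambda\zeta^{-1}T^{1/4}=\lambda^{1/2}\zeta^{-1}$. The same holds for the umklapp $2\to2$ vertex, for which $\max(|K|,|K'|)\ge\pi/2$.

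For the normal $2\to2$ vertex at $K=0$, changing all signs amounts to exchanging the legs on each side. So the kernel vanishes at $K=0$, and it is $O(\lambda^2\zeta^{-2}|K|)$. By \eqref{two} the cost is $\lesssim\lambda\zeta^{-2}$.

The kernel of the umklapp $1\to1$ vertex is odd, hence $O(\lambda^2\zeta^{-2}|\sin\alpha|)$. As $|\Omega|=2|\sin\alpha|$, the cost is again $\lesssim\lambda\zeta^{-2}$.

Since $\varepsilon\le10^{-3}$, all these vertices are negligible. There remains the normal $1\to1$ vertex, whose kernel we call $\nu$. It comes from the triple contractions of a $3\to1$ vertex with a $1\to3$ vertex. By \eqref{subN} and \eqref{subU}, each contribution is bounded by a constant times
\[
\lambda^2\sin^2\alpha\int_{|\Omega|\ge\zeta/2}\frac{\di\alpha_1\di\alpha_2}{|\Omega|}\preceq\lambda^2|\sin\alpha| .
\]
Thus \eqref{nu} holds, $\cW'-\cW$ is negligible, and all the vertices of $\cW$ and $\cW'$ have cost $\preceq1$.

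\paragraph{Truncation of the series.} Let $I_j(s)$ be the time ordered integral of $j$ factors $\cW'$ over $[0,s]$, with $I_0=1$. By Lemma \ref{lem:order}, $\norm{I_j(s)}\preceq\kappa^{j/40}$ for $s\le\lambda^{-2}\kappa^{1/20}$. Choose $J\geq 160/\varepsilon$, so that $I_J=O(\lambda^3)$, and put $U(s):=e^{s\cL_0}\sum_{j=0}^JI_j(s)$. By \eqref{nf},
\[
\Big(\frac{\di}{\di s}-\cL\Big)YU(s)=-Y\cW'e^{s\cL_0}I_J(s)+O(\lambda^3\zeta^{-2})=O(\lambda^3\zeta^{-2}).
\]
Since $e^{s\cL}$ is unitary on the whole of $L^2(\mu)$, Duhamel's formula gives $e^{T\cL}Y=YU(T)+O(\lambda\zeta^{-2})$. As $Y=1+O(\lambda/\zeta)$, we obtain
\begin{equation}\label{smooth}
\cU^T=\cS^TU(T)+O(\lambda\zeta^{-2}).
\end{equation}
By Lemma \ref{lem:order}, replacing $\cW'$ with $\cW$ changes $U(T)$ by $O(\kappa^{10})$. The same lemma gives the bound on $D_T$. This proves Proposition \ref{prop:dyson}. \qed

\paragraph{Proof of Lemma \ref{lem:adm}.} Say that an operator $A$ has \emph{range} $d$ if $(1-Q_{b-d})AQ_b=O(\lambda^M)$ for every $M$, uniformly in $b$. Ranges add under composition, and $\cS^T$ has range $-T$. The operators $\Pi_m$ and $\cW'$ have range $\lambda^{-1}$, because their symbols and kernels are smooth on the scale $\zeta$, so that their Fourier coefficients decay rapidly on the scale $\zeta^{-1}$.

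On the one-phonon space $\|e^{-\theta y}e^{s\cL_0}e^{\theta y}\|\le e^{s\sinh\theta}$. Taking $\theta=\lambda^{2/3}$, we see that $e^{s\cL_0}$ has range $s+\lambda^{-1}$ for $0\le s\le\lambda^{-2}$. In each term of $U(T)$ the durations of the free evolutions add up to $T$. Hence $\cS^TU(T)$ and $\cU_0^T$ have range $C\lambda^{-1}$. By \eqref{smooth} and \eqref{dyson},
\[
(1-Q_{b-C/\lambda})D_TQ_b=O(\kappa^{10}).
\]
The lemma follows, since $\norm{\Psi_f-Q_{-\ell}\Psi_f}\lesssim\kappa^{10}$ by \eqref{EPsi}, and $\lambda^{-1}\ll\ell$. \qed

\section{Proof of Lemma \ref{lem:cone}}\label{app:cone}

Bounds on the propagation of perturbations in anharmonic lattices are classical, see \cite{BM} and the references therein. Here we need the sharp value of the speed, which we obtain from a weighted energy estimate.

For a stationary solution of \eqref{eomu}, the variable $|u_y(0)|+\int_0^1|\di u_y/\di s|\,\di s$ has all its moments bounded uniformly in $\beta$. Therefore, for every $M$,
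\begin{equation}\label{tail}
\mu\Big(\sup_{0\le s\le1}|u_y(s)|>R\Big)\le C_MR^{-M}.
\end{equation}
This bound also gives the standard construction of the flow. It holds for the periodic chains of $N$ particles centered at the origin, which preserve the product measure. By the Borel-Cantelli lemma, on a fixed time interval their solutions are bounded by $N^{1/4}$ for all large $N$. Iterating the integral equation, the solutions for $N$ and $N+1$ differ at a fixed site by at most $2N^{1/4}(CN^{1/2})^n/n!$, with $n\asymp N$. So they converge to a solution whose law is $\mu$ at all times. The same iteration gives uniqueness among the solutions which are $O((1+|y|)^{1/4})$, hence the group property and the covariance under translations.

Let $L:=\lfloor\lambda^{-3}\rfloor$. We call a solution \emph{good} if $|u_y(s)|\le\lambda^{-1/4}$ for $|y|\le L+1$ and $|s|\le s_*$. By \eqref{tail}, a solution is good outside an event of probability $O(\lambda^M)$, for every $M$. For two good solutions, the difference $z=u-u'$ satisfies
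\[
\frac{\di z_y}{\di s}=-\frac12(z_{y+1}-z_{y-1})+O(\lambda^{1/2})\big(|z_{y+1}|+|z_{y-1}|\big),\qquad|y|\le L .
\]
Let $|y_0|\le L/2$ and $\lambda^{1/2}\le\theta\le1$. Put $e_y:=e^{-\theta|y-y_0|}$ and $\mathsf N^2:=\sum_{|y|\le L}e_y^2z_y^2$. We sum by parts and use $|e_{y+1}^2-e_y^2|=2e_ye_{y+1}\sinh\theta$, obtaining
\[
\Big|\frac{\di\mathsf N^2}{\di s}\Big|\le2\big(\sinh\theta+C\lambda^{1/2}\big)\mathsf N^2+C\lambda^{-1/2}e^{-\theta L}.
\]
Since $s_*\ll L$, Gronwall's inequality gives
\begin{equation}\label{stab}
|z_{y_0}(s)|\le e^{(\sinh\theta+C\lambda^{1/2})|s|}\,\mathsf N(0)+e^{-\theta L/4},\qquad|s|\le s_* .
\end{equation}

\paragraph{Proof of \eqref{cone1}.} Let $u'(0)$ be obtained from $u(0)$ by resampling independently the variables with $y>2\ell$. The left hand side of \eqref{cone1} is at most the $L^2$ norm of $(\cU^{-s}G)(u)-(\cU^{-s}G)(u')$. The function $\cU^{-s}G$ depends only on the numbers $\lfloor u_{y_0}(-s)/\Delta\rfloor$ with $|y_0+s|\le\ell$. For such $y_0$ we take $\theta=\lambda^{1/6}$ in \eqref{stab}. If both solutions are good, then $\mathsf N(0)\le\lambda^{-1}e^{-\theta(\ell+s)}$, and so
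\[
|z_{y_0}(-s)|\le\lambda^{-1}\exp\big(C\lambda^{1/2}s_*-\lambda^{1/6}\ell\big)+e^{-\theta L/4}\le\Delta^2 .
\]
Here we used $\lambda^{1/2}s_*\asymp\lambda^{-7/4}\ll\lambda^{-9/5}\ll\lambda^{1/6}\ell$. The variable $u_{y_0}(-s)$ has a bounded unimodal density, so it lies within $\Delta^2$ of $\Delta\Z$ with probability $O(\Delta)$. Hence the two values of $\cU^{-s}G$ coincide outside an event of probability $O(\lambda^M)$. H\"older's inequality and $\norm G_{L^4(\mu)}\le\beta^2$ give the claim.

\paragraph{Proof of \eqref{cone2}.} We may replace $\cE_f$ with the quadratic form obtained by keeping only the variables with $|y|\le\ell$. Let $u'(0)$ be obtained from $u(0)$ by resampling these variables according to their conditional law given $\cF'$. Then $u'(0)$ has law $\mu$, and the left hand side of \eqref{cone2} is at most the $L^2$ norm of $(\cU^s\cE_f)(u)-(\cU^s\cE_f)(u')$. We take $\theta=\lambda^{1/2}$ in \eqref{stab}. Since $\mathsf N(0)\lesssim\sqrt\ell\,\Delta$, for good solutions we get $|z_{y_0}(s)|\le\Delta^{1/2}$ for all $|y_0|\le L/2$. So on the good event the difference is $O(\lambda)$. On its complement we use H\"older's inequality as before. \qed

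\end{document}
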